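\documentclass[oneside]{amsart}

\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\VV}{\mathbb{V}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\val}{\mathfrak{v}}
\newcommand{\kf}{Khovanskii-finite}
\newcommand{\step}[1]{\smallskip\noindent\textbf{Step #1.}}

\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\divi}{div}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{rem}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
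\newtheorem{example}[theorem]{Example}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{notation}[theorem]{Notation}

\title[Khovanskii-finite rationally connected varieties]{Khovanskii-finite valuations on rationally connected varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a projective variety in characteristic zero admits a Khovanskii-finite valuation whenever it is smooth in codimension one and its smooth locus is rationally connected. In particular, every Fano variety, with any polarization, has an equivariant degeneration to a (not necessarily normal) toric variety. The valuation comes from a flag through any prescribed smooth point, which we prove to be a set-theoretic complete intersection. As applications, we obtain finite Khovanskii bases for all invariant rings of reductive groups and for all klt singularities.
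\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation}
A toric degeneration turns questions about a polarized variety into questions about a polytope and a semigroup. For example, it produces a completely integrable system on a smooth complex projective variety \cite{HK}, and a prime cone of maximal dimension in a tropicalization \cite{KM}. Here and below, toric varieties are reduced and irreducible, but need not be normal.

Let $S$ be the homogeneous coordinate ring of a projective variety $X$. A homogeneous valuation on $S$ is \emph{Khovanskii-finite} if its values form a finitely generated semigroup of rank $\dim X+1$. Anderson showed that such a valuation gives a $\GG_m$-equivariant toric degeneration of the polarized variety $X$ \cite{And}. Conversely, all equivariant toric degenerations arise in this way \cite{KMM}. The existence problem is therefore the following.

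\begin{question}[{\cite[Question 1.1]{IM}, cf.~\cite[Problems 1 and 2]{KM}}]\label{q:1}
For which projective varieties $X=\Proj S$ is there a Khovanskii-finite valuation on $S$?
\end{question}

Two general results come close to an affirmative answer. Anderson, K\"uronya and Lozovanu found valuations whose Newton--Okounkov body is a rational simplex \cite{AKL}. Kaveh, Manon and Murata found valuations of rank $\dim X$ with finitely generated associated graded ring, and hence degenerations to varieties with a torus action of complexity one \cite{KMM}. Both constructions cut $X$ down to a curve. The last step requires a divisor class on that curve to be torsion, and this can fail. It fails for very general polarizations of curves of genus at least two \cite{AKL,KMM} and for very general rational plane curves of degree at least four \cite{IW}. Ilten and Mokhtar determined when it holds for rational curves of arithmetic genus two \cite{IM}, and gave toric degenerations of Fano varieties as a motivation for studying rational curves.

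The positive answers to Question \ref{q:1} that we know of use special structure, such as a large group action, a cluster structure, explicit equations, or a curve section of small genus. See the introductions of \cite{KM,KMM}. In this paper we give a positive answer for all Fano varieties, and more generally for all normal varieties with rationally connected smooth locus.

\begin{rem}
Our special fibers are toric in the sense of \cite{And,KMM}. We make no claim about their normality, which is required in many applications to mirror symmetry.
\end{rem}

\subsection{Approach and Results}
We work over an algebraically closed field $\KK$ of characteristic zero. Let $X=\Proj S$ have dimension $n$ and degree $d$. Assume that $X$ is smooth in codimension one and that its smooth locus is rationally connected. Our main result, Theorem \ref{thm:main}, says that \emph{through every smooth point $p$ of $X$ there is a flag, cut out by hypersurfaces, whose valuation on $S$ is Khovanskii-finite}. There is no restriction on the dimension or the polarization.

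We prove this by finding $n$ forms whose only common zero is $p$. Let $U$ be a general linear curve section through $p$, and let $\xi$ be the class of $\CO_U(1)(-dp)$ in its Jacobian. If $\xi$ is torsion, we are done. Otherwise, the multiples $k\xi$ can still be represented by divisors supported at a bounded number of points. Thus there are forms of arbitrarily large degree that vanish on $U$ only at $p$ and at a bounded residual divisor. We remove this residual divisor by changing the curve.

To do so, we join its points by a rational curve. We then place this curve on a complete intersection surface on which $U$ is set-theoretically a hypersurface section (Proposition \ref{prop:surface}). On that surface we find a hypersurface section on which a divisor supported along $U$ is torsion (Proposition \ref{prop:torsion}). These constructions can be carried out in a bounded family, independently of $k$. For large $k$, Serre vanishing then gives a new complete intersection curve on which the required class is torsion (Proposition \ref{prop:remove}).

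The model for our argument is Murthy's theorem that a rationally trivial point of a smooth affine variety is a complete intersection \cite{Mur}. Changing generators by elementary operations and subtracting one complete intersection from another are standard techniques in that subject, see \cite{BS}. The new difficulty in the projective setting is that the degrees of all the equations must be controlled.

Recent work of Z.~Xu \cite{ZXu} and of Chen and Tseng \cite{CT} shows that our hypotheses hold for singular Fano varieties with klt singularities. Using this, we obtain Khovanskii-finite valuations for all varieties of Fano type and all invariant rings of reductive groups (Theorem \ref{thm:fano}). We also show that every klt singularity has a full rank valuation with finitely generated value semigroup (Theorem \ref{thm:klt}). Theorem \ref{thm:main} itself, and its application to smooth Fano varieties, are independent of \cite{ZXu,CT}.

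Rational curves and valuations are reviewed in \S\ref{sec:prelim}. The three constructions described above occupy \S\ref{sec:surface}, \S\ref{sec:torsion} and \S\ref{sec:remove}, the last of which ends with the proof of Theorem \ref{thm:main}. The applications are in \S\ref{sec:fano}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Forms and Rational Curves}
Let $X=\Proj S\subset\PP^r$ be an integral projective variety of dimension $n$, with smooth locus $X^\circ$. A \emph{form} is a homogeneous element of $S$, and $\VV(f_1,\ldots,f_i)\subset X$ is the zero scheme of the forms $f_1,\ldots,f_i$. In local computations we trivialize $\CO(1)$ and treat forms as functions. The letters $\epsilon,\epsilon'$ always denote units of a local ring.

We use two standard facts throughout. First, sections of $\CO(k)$ on a fixed closed subscheme lift to forms when $k$ is large. Second, Bertini's theorems hold for any linear system on an integral variety. A general member is reduced off the base locus, and smooth off the base locus and the singular locus. It is irreducible if the system has no fixed components and its image has dimension at least two. When we need the member to be integral, the base locus will lie in a Cohen--Macaulay open set, so no embedded components occur.

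A morphism $\nu:\PP^1\to X^\circ$ is \emph{very free} if $\nu^*T_{X^\circ}$ is ample. We say that $X^\circ$ is \emph{rationally connected} if such a morphism exists. In that case the very free curves sweep out a dense open set $X^{\mathrm{vf}}$, and any finite subset of $X^{\mathrm{vf}}$ lies on a very free curve \cite[IV.3.9]{Kol}. Rational connectedness is preserved by extension of the ground field.

\begin{lemma}\label{lem:curve}
Assume that $n\geq 2$. Let $U\subset X^\circ$ be a smooth complete curve and let $p\in U$. Every non-empty finite subset of $(U\cap X^{\mathrm{vf}})\setminus\{p\}$ lies on a complete rational curve $C\subset X^\circ\setminus\{p\}$ such that $C\cup U$ has only nodes as singularities. If $n\geq 3$, we may take $C$ to be smooth.
\end{lemma}
\begin{proof}
Take a very free curve $\nu$ through the given points. Precompose it with a map $\PP^1\to\PP^1$ of large degree, and mark one preimage of each point. All summands of $\nu^*T_{X^\circ}$ now have degree as large as we like. The deformations of $\nu$ that fix the images of the marked points are then unobstructed. They vary independently the derivatives at the marked points and the $1$-jets at any three other points. By the usual dimension count, as in \cite[II.3.14]{Kol}, a general such deformation has the required properties.
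\end{proof}

\subsection{Valuations and Khovanskii-Finiteness}
By a \emph{graded domain} we mean a finitely generated $\KK$-domain $R=\bigoplus_{k\geq0}R_k$ with $R_0=\KK$. All valuations are trivial on $\KK$.

\begin{definition}
A valuation on a graded domain $R$ is \emph{homogeneous} if the value of each element is the least value of its homogeneous components. It is \emph{\kf{}} if, in addition, its value semigroup is finitely generated and generates a group of rank $\dim R$.
\end{definition}

\noindent Elements whose values generate this semigroup form a \emph{Khovanskii basis}.

\begin{construction}\label{const:flag}
Let $p\in X^\circ$. We say that forms $f_1,\ldots,f_n$ \emph{isolate} $p$ if $p$ is their only common zero and $df_1,\ldots,df_{n-1}$ are linearly independent at $p$. In this case every component of $\VV(f_1,\ldots,f_i)$ contains $p$. These sets are therefore irreducible, and they form a flag that is smooth at $p$.

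Choose a linear form $f_0$ with $f_0(p)\neq0$, and complete the functions $t_i=f_i/f_0^{\deg f_i}$, $1\leq i<n$, to local coordinates $t_1,\ldots,t_n$ at $p$. For $0\neq f\in S_k$, let $\omega(f)\in\ZZ^n$ be the lexicographically smallest exponent in the expansion of $f/f_0^k$. Then
\[
\val(f)=(k,\omega(f))
\]
defines a homogeneous valuation on $S$, with values in $\ZZ^{n+1}$ ordered lexicographically.
\end{construction}

The next proposition is a version of the criteria in \cite[Proposition 14]{AKL} and \cite[Theorem 3.5]{IW}.

\begin{proposition}\label{prop:criterion}
If $f_1,\ldots,f_n$ isolate $p$, then $\val$ is \kf{} and its Newton--Okounkov body is a simplex.
\end{proposition}
\begin{proof}
Let $d=\deg X$ and $d_i=\deg f_i$. By B\'ezout's theorem, $f_n$ vanishes at $p$ to order $d\,d_1\cdots d_n$ on the curve of the flag. If $\mathbf e_1,\ldots,\mathbf e_n$ is the standard basis of $\ZZ^n$, then
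\[
\val(f_0)=(1,0),\qquad \val(f_i)=(d_i,\mathbf e_i)\quad(1\leq i<n),\qquad \val(f_n)=(d_n,d\,d_1\cdots d_n\mathbf e_n).
\]
The slice at height one of the cone $\Lambda$ spanned by these vectors is a simplex of volume $d/n!$. The Newton--Okounkov body contains this simplex and has the same volume \cite[Theorem A]{LM}, so they are equal. Hence all values of $\val$ lie in $\Lambda$. The algebra of the value semigroup is thus a submodule of $\KK[\Lambda\cap\ZZ^{n+1}]$, which is a finite module over the algebra generated by $\val(f_0),\ldots,\val(f_n)$. This proves finite generation.
\end{proof}

\begin{rem}\label{rem:veronese}
Let $R$ be a graded domain with a Veronese subring $S$ to which Proposition \ref{prop:criterion} applies. After rescaling the grading, write $R\subset\KK(X)[t]$. The flag gives a valuation $\omega$ on $\KK(X)$, and $\varphi t^k\mapsto(k,\omega(\varphi))$ is a homogeneous valuation on $R$. Every homogeneous element of $R$ has a power in $S$, so the values of $R$ and of $S$ span the same cone. The end of the proof above shows that this valuation is \kf{}.
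\end{rem}

\section{Rationally Connected Varieties}

In this section we prove our main result.

\begin{theorem}\label{thm:main}
Let $X=\Proj S\subset\PP^r$ be an integral projective variety of dimension $n\geq1$. Assume that $X$ is smooth in codimension one and that $X^\circ$ is rationally connected. Let $p$ be any point of $X^\circ$.
\begin{enumerate}
\item There are forms $f_1,\ldots,f_n$ that isolate $p$.
\item The valuation on $S$ defined by their flag is \kf{}.
\end{enumerate}
\end{theorem}

The second part follows from the first by Proposition \ref{prop:criterion}. If $n=1$, then $X\cong\PP^1$ and the first part is clear. We assume from now on that $n\geq2$.

\begin{notation}
Let $l_1,\ldots,l_{n-1}$ be general linear forms vanishing at $p$, and put $U=\VV(l_1,\ldots,l_{n-1})$. This is a smooth connected curve of degree $d=\deg X$. It lies in $X^\circ$ and meets $X^{\mathrm{vf}}$. We write $J(U)$ for its Jacobian and set
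\[
\xi=[\CO_U(1)(-dp)]\in J(U).
\]
\end{notation}

\subsection{Adapted Surfaces}\label{sec:surface}
Our first task is to cut $X$ down to a surface containing both $U$ and a given rational curve. A general such surface will not do, because $U$ must remain proportional to the hyperplane class.

\begin{definition}
An \emph{adapted surface} is an integral surface $Y=\VV(g_1,\ldots,g_{n-2})$, together with a form $u$, such that:
\begin{enumerate}
\item the zero set of $u$ on $Y$ is $U$;
\item $Y$ is smooth at $p$;
\item all but finitely many points of $Y$ are smooth points of both $X$ and $Y$.
\end{enumerate}
\end{definition}

\noindent The form $u$ may vanish to high order along $U$. Note that $Y\cap X^\circ$ is a local complete intersection, hence Cohen--Macaulay.

\begin{proposition}\label{prop:surface}
Let $C$ be a rational curve as in Lemma \ref{lem:curve}. There is an adapted surface $Y\supset C$ that is smooth along $C\setminus U$ and on which $C$ is $\QQ$-Cartier.
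\end{proposition}
\begin{proof}
If $n=2$, take $Y=X$ and $u=l_1$. Assume that $n\geq3$, so that $C\cong\PP^1$. Put $\Sigma=C\cap U$ and $s=\#\Sigma\geq1$, and let $\sigma\in H^0(\CO_{\PP^1}(s))$ have divisor $\Sigma$. After a general linear change of $l_1,\ldots,l_{n-1}$, each $l_j|_C$ vanishes simply at the points of $\Sigma$, and $l_{n-2},l_{n-1}$ have no other common zero on $C$.

\step{1} \emph{We cut down to a threefold.} For $1\leq i\leq n-3$ and large $e$, put
\[
g_i=l_i^{\,e}+\sum_{j>i}l_jh_{ij},
\]
where the forms $h_{ij}$ are general subject to $g_i|_C=0$. This condition can be met because $l_{n-2},l_{n-1}$ generate the ideal of $\Sigma$ on $C$. Let $Z=\VV(g_1,\ldots,g_{n-3})$. By the triangular shape of the equations, the zero set of $l_{n-2},l_{n-1}$ on $Z$ is $U$.

On $\VV(g_1,\ldots,g_{i-1})$, the linear system spanned by the possible $g_i$ is birational and has base locus $C\cup U$. Its members can have any conormal vector as their differential at a given point of $C\setminus\Sigma$. Hence $Z$ is an integral threefold, smooth at all its points in $X^\circ\setminus U$, and $\dim(Z\setminus X^\circ)\leq1$.

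On $C$ we have the relation $l_{i+1}\cdot(l_{n-1}/\sigma)=l_{n-1}\cdot(l_{i+1}/\sigma)$, whose coefficients do not vanish on $\Sigma$. So for a general choice, $h_{i,i+1}$ has no zero on $\Sigma\cup\{p\}$. At these points $dg_1,\ldots,dg_{n-3},dl_{n-1}$ are therefore linearly independent.

\step{2} \emph{We change the two equations of $U$ until one of them is general on $C$.} Put $q_0=l_{n-2}$ and $q_1=l_{n-1}$, and define
\[
q_{i+1}=\lambda_iq_{i-1}^{m_i}+q_ih_i\qquad(i\geq1).
\]
Here $\lambda_i\in\KK^*$, and $h_i$ is a form with no zero on $\Sigma\cup\{p\}$. The exponents $m_i\geq2$ are multiples of $s$. Inductively, the zero set of $q_i,q_{i+1}$ on $Z$ is $U$, and $dq_i$ is non-zero on $Z$ at each point of $\Sigma\cup\{p\}$. We may write $q_i|_C=\sigma r_i$, where $r_i\in H^0(\CO_{\PP^1}(z_i))$ has no zero on $\Sigma$. Then
\[
r_{i+1}=\lambda_i\rho_i+r_ih_i,\qquad \rho_i=\sigma^{m_i-1}r_{i-1}^{m_i},
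\]
and $\rho_i$ is coprime to $r_i$. We take $m_i$ so large that $z_{i+1}>3z_i$ and that every section of $\CO_{\PP^1}(z_{i+1}-z_i)$ is the restriction of a form. These requirements do not depend on the $\lambda_j$ or $h_j$.

Let $P_i$ be the space of choices of $(\lambda_j,h_j)_{j<i}$. It is open in an affine space. For $i\geq2$, let $\delta_i$ be the codimension of the image of $r_i:P_i\to H^0(\CO_{\PP^1}(z_i))$. We claim that
\begin{equation}\label{eq:codim}
\delta_{i+1}\leq\max\{\delta_i-1,0\}.
\end{equation}
Fix a general point of $P_i$. The image of the differential of $r_i$ has codimension $\delta_i$. It contains $r_i$ itself, since we may rescale $(\lambda_{i-1},h_{i-1})$. Let $B$ be the coordinate ring of the finite scheme $\{r_i=0\}$, and trivialize all line bundles on that scheme. The image of the differential then restricts to a subspace $H\subset B$ of codimension $\delta_i$.

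By semicontinuity, we may bound the generic rank of the differential of $r_{i+1}$ from below by its rank at a point with $\lambda_i=0$. At such a point, varying $h_i$ gives all multiples of $r_i$. Modulo these, the remaining variations span $\KK\rho_i+h_iH\subset B$. The element $\rho_i$ is a unit of $B$, and $h_i$ can be any element of $B$. Choose it to be a unit, and if $\delta_i>0$ choose it so that $\rho_i/h_i\notin H$. This proves \eqref{eq:codim}.

We now fix $i\geq2$ with $\delta_i=0$.

\step{3} \emph{We arrange that certain values are roots of unity.} The number $\kappa=z_i/s$ is an integer. Consider the rational function
\[
\psi=r_i/\sigma^\kappa
\]
on $C$. We claim that there is a point of $P_{i+1}$ at which the zeros of $r_{i+1}$ are simple and $\psi$ takes a root of unity as its value at each of them.

Start at a general point of $P_i$. Then $r_i$ is a general section, and the differential of $r_i:P_i\to H^0(\CO_{\PP^1}(z_i))$ is surjective. By Riemann--Hurwitz, $d\psi$ has $z_i+s-2$ zeros on $C\setminus\Sigma$. They are distinct by Bertini's theorem, and none is a zero of $r_i$. Select $z_i-1$ of them. Let $(\lambda_i,h_i)$ be general subject to $r_{i+1}$ vanishing at the selected points. The zeros of $r_{i+1}$ are then simple, and $d\psi$ does not vanish at the other $z_{i+1}-z_i+1$ of them.

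Order the zeros $y$ of $r_{i+1}$ on an irreducible \'etale neighborhood of this point of $P_{i+1}$. The values $\psi(y)$ define a morphism $\Psi$ from this neighborhood to $\GG_m^{z_{i+1}}$. We show that its differential is surjective.

A first order variation $\dot h$ of $h_i$ moves $y$ by a non-zero multiple of $\dot h(y)$. It does not change $\psi(y)$ at the selected points. It changes the other values arbitrarily, since their number equals $h^0(\CO_{\PP^1}(z_{i+1}-z_i))$. On the other hand, a variation in $P_i$ changes the value at a selected point $y$ by $\dot r_i(y)/\sigma(y)^\kappa$, and these $z_i-1$ numbers are arbitrary. Thus $\Psi$ is dominant. The claim follows because torsion points are Zariski dense in a torus.

\step{4} \emph{We construct the surface.} Fix a point of $P_{i+1}$ as in Step 3, and put $f=q_i$ and $g=q_{i+1}$. Let $M$ be large and sufficiently divisible, and put $o=(\kappa+1)M$. On $C$ we have $\sigma^o-f^M=\sigma^o(1-\psi^M)$. This section is divisible by $g|_C=\sigma r_{i+1}$, and the quotient vanishes on $\Sigma$. Let $h$ be a general form lifting the quotient, and set
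\[
u=f^M+gh,\qquad\text{so that}\qquad u|_C=\sigma^o.
\]
We have $h(p)\neq0$. Moreover $h|_U$ has a simple zero at each point of $\Sigma$, because $C$ and $U$ have different tangent lines there. Finally, let $h'$ be a general form lifting $r_{i+1}^o$, and set
\[
g_{n-2}=g^o-uh',\qquad Y=Z\cap\VV(g_{n-2}).
\]
Then $C\subset Y$, and the zero set of $u$ on $Y$ is $U$. As in Step 1, $Y$ is integral and smooth at all its points in $X^\circ\setminus U$, and $Y\setminus X^\circ$ is finite. For smoothness along $C\setminus\Sigma$, we use that the conormal bundle of $C$ in $Z$ has rank two. At $p$ we have $dg_{n-2}=-hh'\,dg\neq0$. So $Y$ is smooth at $p$, and hence at all but finitely many points of $U$.

It remains to examine a point $x\in\Sigma$. Let $g,y$ generate the ideal $\cI_U$ in the regular local ring $\CO_{Z,x}$. On the smooth surface $\{g=0\}$ the function $f$ vanishes only along $U$, so $f\equiv\epsilon y^a\pmod g$ for some $a\geq1$. Since $h'(x)\neq0$, the surface $Y$ has a local equation
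\[
\epsilon^My^{aM}+gw=0,\qquad w\equiv h\pmod{\cI_U}.
\]
The functions $g,y,w$ are local coordinates. Thus $Y$ has a singularity of type $A_{aM-1}$ at $x$. Such a singularity is $\QQ$-factorial, so $C$ is $\QQ$-Cartier.
\end{proof}

\subsection{Torsion Data}\label{sec:torsion}
Every divisor of degree zero on $C$ is principal on its normalization. We now transfer such a relation to a hypersurface section of $Y$, on which it will hold in the Picard group of the singular curve itself.

\begin{definition}
Let $(Y,u)$ be an adapted surface. Let $v$ be a form such that $V=Y\cap\VV(v)$ is an integral curve not containing $p$. For $x\in U\cap V$, let $D_x$ be the effective Cartier divisor on $V$ that is supported at $x$ and has local equation $u$. A \emph{torsion datum} consists of such a form $v$ and integers $e_x$, for $x\in U\cap V$, such that $\sum e_xD_x$ is torsion in $\Pic V$. Its \emph{class} is the class in $\Pic U$ of
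\[
E=\sum_x e_x\ord_x(v|_U)\cdot x.
\]
\end{definition}

\begin{proposition}\label{prop:torsion}
Let $\eta\in J(U)$ and let $k_0$ be a positive integer. There is an adapted surface carrying a torsion datum whose class is a positive multiple of $\eta$, and for which $k_0$ divides $\deg v$.
\end{proposition}
\begin{proof}
Represent $\eta$ by a non-zero divisor $D$ supported in $(U\cap X^{\mathrm{vf}})\setminus\{p\}$. Apply Lemma \ref{lem:curve} to its support, and then Proposition \ref{prop:surface}, to obtain $C$ and $(Y,u)$. Let $\mu$ be the order of vanishing of $u$ along $U$. Since $C$ is rational, it has a rational function $\phi$ whose divisor on the normalization is $N_1D$. We take $N_1>0$ divisible by $\mu$ and by all the numbers $\ord_x(u|_C)$, $x\in C\cap U$. We may then write
\[
\ord_x\phi=n_x\ord_x(u|_C),\qquad n_x\in\ZZ.
\]
Put $n_x=0$ for $x\in U\setminus C$. The large integers $\deg c$, $e$ and $N$ chosen below are all taken to be multiples of $k_0$.

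\step{1} \emph{We complete $C$ to a hypersurface section.} Let $MC$ be Cartier, with $M>0$. A general form $c$ of large degree vanishing on $MC$ has divisor $MC+C'$ on $Y$. The curve $C'$ is smooth and transversal to $C$. It avoids $p$, $C\cap U$, and the singular points of $X$, $Y$ and $C$. The reduced curve $W=C\cup C'$ is thus nodal, and its nodes are smooth points of $Y$ outside $U$. Extend $\phi$ by the constant $1$ on $C'$. Let $Q$ be the set of nodes at which the two values of $\phi$ differ.

\step{2} \emph{We write $\phi$ as a quotient of forms.} Let $b$ be a general form of large degree $e$ that vanishes on $Q$ and lies in $(u^{-n_x},c)\CO_{Y,x}$ whenever $n_x<0$. Then $\phi b$ is a regular section on $W$. Let $a$ be a general form that restricts to $\phi b$ on $W$ and lies in $(u^{n_x},c)\CO_{Y,x}$ whenever $n_x>0$. These two conditions are locally compatible, so $a$ exists for large $e$. By generality, in $\CO_{Y,x}$ we have
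\begin{equation}\label{eq:ab}
a=\epsilon u^{n_x}+\epsilon'c\quad\text{if }n_x>0,\qquad
b=\epsilon u^{-n_x}+\epsilon'c\quad\text{if }n_x<0.
\end{equation}
All other zeros of $a$ or $b$ on $W$ are common to both, lie outside $U$, and are simple on each branch of $W$. The product $ab$ does not vanish at $p$ or on $Y\setminus X^\circ$.

Every common zero $q$ of $a$ and $b$ on $Y$ is a smooth point of $Y$ outside $U$, and $a,b$ are local coordinates there. For $q\in Q$ this holds because $a/b$ has different values on the two branches of $W$. For the other common zeros it holds by the generality of $a$. The curves $\{a=0\}$ and $\{b=0\}$ are transversal to each branch of $W$ through $q$. Therefore $c$ vanishes to the same order $t_q\geq0$ on both curves.

\step{3} \emph{We define the curve $V$.} For large $N$, put
\[
v=u^Nc\,(a+b)+abh,
\]
where $h$ is a form to be chosen. At each common zero $q$ of $a$ and $b$ we can write
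\[
u^Nc\,(a+b)=\epsilon a^{t_q+1}+\epsilon'b^{t_q+1}+ab\,r_q.
\]
Let $h$ be general subject to $h\equiv-r_q\pmod{\fm_q^{2t_q+2}}$ for all $q$. The length of these conditions does not depend on $N$, so they can be met. After changing the units, we obtain
\begin{equation}\label{eq:vq}
v=\epsilon a^{t_q+1}+\epsilon'b^{t_q+1}\qquad\text{in }\CO_{Y,q}.
\end{equation}
The possible forms $v$ span a birational linear system on $Y$ whose base locus is a finite subset of $\{ab=0\}$. So $V=Y\cap\VV(v)$ is integral and avoids $p$. Also, $h$ is non-zero at each zero of $ab$ on $U$.

\step{4} \emph{We compute the divisor of $a/b$ on $V$.} Outside $U$, the curve $V$ meets $\{ab=0\}$ only at the common zeros $q$. By \eqref{eq:vq}, $(a/b)^{t_q+1}$ is a unit of $\CO_{V,q}$.

Let $x\in U$ be a zero of $a$. In $\CO_{V,x}$ we have $a(bh+u^Nc)=-u^Ncb$, so $a$ is a unit times $u^Nc$. If $x\notin W$, then $c$ is a unit. If $x\in W$, then $n_x>0$, and \eqref{eq:ab} shows that $c$ is a unit times $u^{n_x}$ in $\CO_{V,x}$. The zeros of $b$ are treated in the same way. Thus $a/b$ is a unit times $u^{e_x}$ at each $x\in U\cap V$, where
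\[
e_x=\begin{cases}N+n_x&\text{if }a(x)=0,\\ -N+n_x&\text{if }b(x)=0,\\ 0&\text{otherwise.}\end{cases}
\]
A suitable power of $a/b$ therefore has a positive multiple of $\sum e_xD_x$ as its Cartier divisor. This gives a torsion datum.

Since $v|_U=abh$, equation \eqref{eq:ab} gives
\[
E=N\divi\big((a/b)|_U\big)+\sum_x n_x\ord_x(c|_U)\cdot x.
\]
For $x\in C\cap U$, the ring $\CO_{Y,x}$ is Cohen--Macaulay, so
\[
\mu\ord_x(c|_U)=\dim_\KK\CO_{Y,x}/(u,c)=M\ord_x(u|_C).
\]
Hence $E$ is linearly equivalent to $(MN_1/\mu)D$.
\end{proof}

\subsection{Removing the Residual Divisor}\label{sec:remove}
The next result says that a torsion datum suffices to isolate $p$, provided that its class is a suitable large multiple of $\xi$.

\begin{proposition}\label{prop:remove}
Consider an adapted surface $(Y,u)$ and a torsion datum $(v,(e_x))$. Let $j>0$ be such that $j\sum e_xD_x$ is principal, and put $\beta=1-\min_x e_x$. There is a number $\alpha_0$ with the following property. If the class of the torsion datum equals
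\[
k\xi,\qquad k=\beta(\alpha\deg u-\deg v),
\]
for some multiple $\alpha\geq\alpha_0$ of $j$, then there are forms that isolate $p$.

If the surface and the torsion datum vary in an algebraic family over a variety $T$, then a single $\alpha_0$ works over a dense open subset of $T$.
\end{proposition}
\begin{proof}
A torsion divisor has degree zero, so $\beta\geq1$. Put $m_x=e_x+\beta$. These integers are positive, and at least one equals $1$. Let $m$ be the largest. For a large multiple $\alpha$ of $j$, put $\ell=\alpha\beta\deg u$. Then
\begin{equation}\label{eq:onV}
\CO_V(\ell)\cong\CO_V\Big(\alpha\sum m_xD_x\Big).
\end{equation}
For $0\leq i\leq m$, let $\cJ_i\subset\CO_Y$ be the ideal sheaf that is trivial outside $U\cap V$ and has stalks
\[
\cJ_{0,x}=(u^{\alpha m_x},v^{m_x}),\qquad
\cJ_{i,x}=\begin{cases}(u^{\alpha m_x-1},v^{m_x-i})&\text{if }1\leq i<m_x,\\ \CO_{Y,x}&\text{if }i\geq m_x.\end{cases}
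\]
The restriction map $\cJ_0\to\cJ_0\CO_U\oplus\cJ_0\CO_V$ is surjective. Let $\cK$ be its kernel.

\step{1} \emph{We show that $H^1(\fm_p\cK(\ell))=0$ for large $\alpha$.} Let $U'=Y\cap\VV(u)$, a thickening of $U$. At each point of $U\cap V$ the pair $u,v$ is a regular sequence. It follows that $\cK$ contains $uv\cJ_1\cong\cJ_1(-\deg u-\deg v)$, with quotient the kernel of $\cJ_0\CO_{U'}\to\CO_U$. This quotient does not depend on $\alpha$. All the $\cJ_i$ are trivial near $p$, so the sheaf $\fm_p\cK/\fm_puv\cJ_1$ does not depend on $\alpha$ either. By Serre vanishing, its twist by $\CO(\ell)$ has no first cohomology for large $\alpha$.

Put $\ell_i=\ell-\deg u-i\deg v$. It remains to show that $H^1(\fm_p\cJ_1(\ell_1))=0$. For $1\leq i<m$ there is an exact sequence
\[
0\longrightarrow\fm_p\cJ_{i+1}(\ell_{i+1})\xrightarrow{\ v\ }\fm_p\cJ_i(\ell_i)\longrightarrow\mathcal N_i\longrightarrow0,
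\]
where $\mathcal N_i=\CO_V(\ell_i)\big(-\sum_{m_x>i}(\alpha m_x-1)D_x\big)$. By \eqref{eq:onV}, $\mathcal N_i$ is the tensor product of a line bundle independent of $\alpha$ with
\[
\CO_V\Big(\sum_{m_x\leq i}m_xD_x\Big)^{\otimes\alpha}.
\]
The divisor in this expression is ample, because $V$ is integral and some $m_x$ equals $1$. So $H^1(\mathcal N_i)=0$ for large $\alpha$. Finally, $\cJ_m=\CO_Y$ and $H^1(\fm_p(\ell_m))=0$ for large $\alpha$. The claim follows by descending induction on $i$.

Choose $\alpha_0$ so that these vanishings hold, $k$ is positive, and all sections of $\CO_Y(\ell)$ lift to forms. We have applied Serre vanishing only to finitely many sheaves and ample line bundles, none depending on $\alpha$. In a family, these sheaves are flat and commute with restriction to fibers over a dense open subset of $T$. Relative Serre vanishing then gives the last statement of the proposition.

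\step{2} \emph{We construct the last two forms.} Assume now that $E$ has class $k\xi$. Since $\ell=k+\beta\deg v$, there is a section $s_U$ of $\CO_U(\ell)$ with divisor
\[
E+\beta\divi(v|_U)+kd\cdot p=\sum m_x\ord_x(v|_U)\cdot x+kd\cdot p.
\]
By \eqref{eq:onV}, there is a section $s_V$ of $\CO_V(\ell)$ with divisor $\alpha\sum m_xD_x$. Step 1 implies that $H^1(\cK(\ell))=0$ and that $\cK(\ell)$ is generated at $p$ by global sections. Near $p$, the sheaf $\cK$ is the ideal of the smooth curve $U$. We can therefore lift $(s_U,s_V)$ to a section $\gamma$ of $\cJ_0(\ell)$ whose zero scheme $\Gamma\subset Y$ is smooth at $p$. We lift $\gamma$ further to a form.

The orders of $s_U$ and $s_V$ at a point $x\in U\cap V$ show that
\[
\gamma=\epsilon u^{\alpha m_x}+\epsilon'v^{m_x}\qquad\text{in }\CO_{Y,x}.
\]
These are the only points of $\Gamma\cap V$. Hence
\[
\theta=(u^\alpha/v)^{m!}
\]
extends from $\Gamma\setminus V$ to a regular section of $\CO_\Gamma(m!\,k/\beta)$, given near $x$ by the unit $(-\epsilon'/\epsilon)^{m!/m_x}$. Its zero set is $(\Gamma\cap U)\setminus V=\{p\}$. A high power of $\theta$ lifts to a form $f_n$. The forms $g_1,\ldots,g_{n-2},\gamma,f_n$ isolate $p$.
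\end{proof}

It is not enough to apply Proposition \ref{prop:torsion} to one multiple of $\xi$, since $\alpha_0$ would then depend on that multiple. We apply it to a generic point instead.

\begin{proof}[Proof of Theorem \ref{thm:main}]
If $\xi$ is torsion, some form vanishes on $U$ only at $p$. Together with $l_1,\ldots,l_{n-1}$, it isolates $p$.

Otherwise, let $G\subset J(U)$ be the identity component of the Zariski closure of $\ZZ\xi$. Choose $k_0>0$ with $k_0\xi\in G$. For any infinite arithmetic progression of multiples $k$ of $k_0$, the points $k\xi$ are Zariski dense in $G$.

Let $F$ be an algebraic closure of the function field of $G$, and let $\eta\in G(F)$ be the generic point. Apply Proposition \ref{prop:torsion} over $F$. We obtain an adapted surface and a torsion datum of class $N\eta$, with $N>0$ and $k_0\mid\deg v$. These objects, together with a trivialization of some positive multiple $j\sum e_xD_x$, are defined over a finitely generated $\KK$-subalgebra of $F$. Let $T$ be its spectrum.

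After shrinking $T$, each closed point $t\in T$ gives an adapted surface and a torsion datum over $\KK$. The numbers $\deg u$, $\deg v$, $e_x$, $\beta$ and $j$ do not depend on $t$. By Proposition \ref{prop:remove}, we may assume the same of $\alpha_0$. The class of the torsion datum defines a morphism $T\to G$. It is dominant, since multiplication by $N$ is surjective on $G$. Its image thus contains a dense open subset of $G$.

As $\alpha\geq\alpha_0$ runs through the multiples of $jk_0$, the numbers $k=\beta(\alpha\deg u-\deg v)$ form an arithmetic progression of multiples of $k_0$. For one of them, $k\xi$ is therefore the class of the torsion datum at some $t\in T$. Proposition \ref{prop:remove}, applied at $t$, gives forms that isolate $p$.
\end{proof}

\begin{rem}
Neither hypothesis of Theorem \ref{thm:main} can be dropped. Smooth curves of genus at least two can fail to have a \kf{} valuation \cite{AKL,KMM}, and so can singular rational curves \cite{IW,IM}. We do not claim that the hypotheses are necessary for a given variety.
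\end{rem}

\begin{rem}
Suppose that $\KK=\overline{\QQ}$. One can check effectively whether given forms isolate $p$. By Theorem \ref{thm:main}, an exhaustive search therefore terminates and produces a \kf{} valuation. Our proof gives no useful bound on the degrees of the forms.
\end{rem}

\section{Fano Varieties and klt Singularities}\label{sec:fano}

Smooth Fano varieties are rationally connected \cite{Cam,KoMiMo}, so Theorem \ref{thm:main} applies to them directly. For singular varieties we use the following result: \emph{the smooth locus of a positive-dimensional klt Fano variety contains a very free rational curve}. This is due to Keel and M\textsuperscript{c}Kernan for surfaces \cite{KeMc}. The general case is proved in the recent preprints \cite{ZXu} and \cite[Corollary 6.2]{CT}.

A normal projective variety $X$ is of \emph{Fano type} if there is a $\QQ$-divisor $\Delta\geq0$ such that $(X,\Delta)$ is klt and $-(K_X+\Delta)$ is ample.

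\begin{theorem}\label{thm:fano}
Let $R$ be a graded domain such that $\Proj R$ is of Fano type. Then $R$ has a \kf{} valuation. This applies in particular to:
\begin{enumerate}
\item the section ring of any ample line bundle on a klt Fano variety;
\item the invariant ring $\KK[W]^G$ of any finite-dimensional representation $W$ of a reductive group $G$.
\end{enumerate}
\end{theorem}
\begin{proof}
Put $X=\Proj R$. If $X$ is a point, the degree gives the required valuation. Otherwise, the anticanonical ring of $X$ is finitely generated by \cite{BCHM}. This gives a birational map $X\dashrightarrow X'$ to a variety with $-K_{X'}$ ample, whose inverse contracts no divisor. Choose a klt pair $(X,\Delta)$ with $K_X+\Delta\sim_\QQ0$. Its pushforward to $X'$ is crepant to it, so $X'$ is a klt Fano variety.

The inverse of $X\dashrightarrow X'$ is an open immersion outside a closed set of codimension at least two. A general deformation of a very free curve in the smooth locus of $X'$ avoids this set \cite[II.3.7]{Kol}. Hence $X^\circ$ is rationally connected. Now apply Theorem \ref{thm:main} to a Veronese subring of $R$ generated in degree one, and use Remark \ref{rem:veronese}.

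Case (1) is immediate. In case (2), either the invariant ring is $\KK$, or its $\Proj$ is the GIT quotient of a projective space. Such a quotient is of Fano type by \cite{BGLM}.
\end{proof}

\begin{example}[Permutation groups]
Let a finite group $G$ permute the variables of a polynomial ring. For any term order, the invariant ring has a finite SAGBI basis only if $G$ is generated by reflections \cite{TT}. Theorem \ref{thm:fano} shows that it nevertheless has a finite Khovanskii basis, with respect to a suitable full rank homogeneous valuation, for every $G$.
\end{example}

Our last result is a local version of Theorem \ref{thm:fano}.

\begin{theorem}\label{thm:klt}
Let $\CO$ be the local ring at a closed point of an $n$-dimensional variety with klt singularities, where $n\geq2$. There is a valuation on $\CO$, positive on the maximal ideal, whose value semigroup is finitely generated of rank $n$. Its associated graded ring is the coordinate ring of an affine toric variety.
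\end{theorem}
\begin{proof}
By \cite[Lemma 1]{CXu}, the singularity has a Koll\'ar component $E$. This is the unique exceptional divisor of a projective birational morphism that is an isomorphism away from the point, such that $-E$ is relatively ample and the resulting pair is plt. The associated graded ring $R$ of $\ord_E$ is therefore a graded domain with $\Proj R=E$. By adjunction, $E$ is of Fano type.

Theorem \ref{thm:fano} gives a \kf{} valuation $\val$ on $R$. By construction, its values are ordered lexicographically and their first coordinate is the degree. Sending $0\neq f\in\CO$ to the value under $\val$ of its initial form defines a valuation on $\CO$ with the same value semigroup. Since this valuation has full rank and $\KK$ is algebraically closed, its associated graded ring is the algebra of that semigroup \cite{KM}.
\end{proof}

\end{document}
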